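\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Arc}{Arc}
\DeclareMathOperator{\WCart}{WCart}
\newcommand{\perf}{\mathrm{perf}}
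\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\begin{document}

\title{Colliding arcs on regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a space of arcs ``over $\mathbf{F}_1$'' to any regular local ring with perfect residue field, and show that two arcs can be made to collide. It follows that log discrepancies are subadditive in the valuation. This gives the summation formula and $\fm$-adic constancy for log canonical thresholds in mixed characteristic, in all dimensions and for arbitrary ramification. We deduce Shokurov's ACC conjecture for regular schemes as the residue characteristic tends to infinity. In a fixed residue characteristic, we reduce it to the principalization of ideals.
\end{abstract}

\maketitle
\tableofcontents

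This paper is motivated by \cite{BL}, but can be read independently of it. The only prisms that appear are written down explicitly.

\section{Introduction}

Bhatt and Lurie \cite[\S\S 9--10]{BL} use the Cartier--Witt stack to test the idea that a regular ring behaves like a smooth algebra over a hypothetical base $\mathbf{F}_1$. Our goal is to put this idea to work in birational geometry. Over a field, smoothness ensures that jets lift without obstruction, and log discrepancies can then be read off from the arc space. In mixed characteristic, jets with values in a fixed discrete valuation ring are usually obstructed. The obstructions disappear if the valuation ring is allowed to vary, much as the Cartier--Witt divisor varies in the definition of $\WCart_X$. The same freedom lets us put two arcs on one semilocal ``curve'' and move them together, although $\Spec(\mathbf{Z}_p)$ has only one closed point. This leads to our main theorem, in which $A(v)$ denotes the log discrepancy.

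\begin{theorem}[Adding valuations]\label{main}
Let $R$ be a regular local ring with perfect residue field, and let $v_1,v_2$ be divisorial valuations centered at its closed point. Then there is another such valuation $v$ with
\[ A(v)\le A(v_1)+A(v_2)\qquad\text{and}\qquad v(h)\ge v_1(h)+v_2(h)\ \text{ for all }h\in R.\]
\end{theorem}

After fixing conventions in \S\ref{s:disc}, we introduce the test objects in \S\ref{s:discs}. In \S\ref{s:arcs}, we identify log discrepancies with codimensions in the arc space (Proposition~\ref{contact}). The collision is constructed in \S\ref{s:fusion}. None of this uses resolution of singularities.

Theorem~\ref{main} can stand in for the vanishing and connectedness theorems that underlie the study of log canonical thresholds in characteristic $0$. In \S\ref{s:lct}, we use it to prove the following.

\begin{theorem}[Summation and $\fm$-adic constancy]\label{madic}
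Let $(R,\fm)$ be a regular local ring of dimension $n$ with perfect residue field, and let $\fa,\fb\subset\fm$ be nonzero ideals.
\begin{enumerate}
\item We have $\lct(\fa+\fb)=\max\{\lambda+\mu : (R,\fa^\lambda\fb^\mu)\text{ is log canonical}\}$. In particular, $\lct(\fa+\fb)\le\lct(\fa)+\lct(\fb)$.
\item Let $(R',\fm',\fa')$ be a second such ring and ideal. Assume that for some $N\ge1$ there is an isomorphism $R/\fm^{N+1}\simeq R'/\fm'^{N+1}$ matching the images of $\fa$ and $\fa'$. Then $|\lct(\fa)-\lct(\fa')|\le n/(N+1)$. If $\lct(\fa+\fm^N)=\lct(\fa+\fm^{N+1})$, then $\lct(\fa)=\lct(\fa')$.
\end{enumerate}
\end{theorem}

The last hypothesis holds whenever $\lct(\fa)$ is computed by a divisor $E$ with $\ord_E(\fa)\le N\ord_E(\fm)$. Note that $R$ and $R'$ may have different characteristics.

In \S\ref{s:acc}, we turn to Shokurov's ACC conjecture. Fix $n$ and a set $I\subset\mathbf{R}_{>0}$ satisfying the descending chain condition. Let $T_{n,I}(p)$ be the set of thresholds
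\[ \sup\Big\{c : \big(R,\ \textstyle\prod_i\fb_i^{b_i}\cdot\prod_j\fa_j^{ca_j}\big)\text{ is log canonical}\Big\}. \]
Here $R$ ranges over regular local rings of dimension $n$ with perfect residue field of characteristic $p\ge0$. The exponents $a_j,b_i$ lie in $I$, the pair $(R,\prod\fb_i^{b_i})$ is log canonical, and the second product is nonempty. No bound is imposed on the ideals or on the ramification of $R$.

\begin{theorem}[Ascending chains of thresholds]\label{acc}\leavevmode
\begin{enumerate}
\item For every $c>0$, there are $\epsilon>0$ and $p_0$ such that $T_{n,I}(p)\cap(c-\epsilon,c)=\emptyset$ for all $p>p_0$.
\item Assume that complete regular local rings of dimension $n$ with algebraically closed residue field admit principalization (Definition~\ref{princ}), as is known for $n\le3$. Then $\bigcup_pT_{n,I}(p)$ satisfies the ascending chain condition.
\end{enumerate}
\end{theorem}

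\begin{warning}
Theorem~\ref{acc} falls short of the full ACC conjecture for regular schemes: for a fixed prime $p$ and $n\ge4$, our result is conditional. Theorems~\ref{main}, \ref{madic} and \ref{acc}~(1) are unconditional.
\end{warning}

\begin{remark}[Earlier work]
For smooth complex varieties, the description of log discrepancies by arcs is due to Musta\c{t}\u{a} and Ein--Lazarsfeld--Musta\c{t}\u{a} \cite{Mu1,ELM}; see \cite{Zh,IR} for positive characteristic. Over $\mathbf{C}$, Theorem~\ref{madic}~(1) follows from the summation formula for multiplier ideals \cite{Mu2} (the inequality is in \cite{DK}). In that setting, part (2) is due to Koll\'ar and de Fernex--Ein--Musta\c{t}\u{a} \cite{Ko1,dFEM}. The ACC conjecture in characteristic $0$ was proved in \cite{dFEM} for smooth varieties and in \cite{HMX} in general. Our \S\ref{s:acc} follows the strategy of \cite{dFM,Ko1,dFEM}, except that the ambient ring and its characteristic vary. The perfectoid test ideals of \cite{MS} give a different substitute for vanishing theorems in mixed characteristic, but their thresholds are not the log canonical ones.

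On the side of arcs, our use of Witt coordinates goes back to Greenberg \cite{Gr}. Varying the valuation ring is in the spirit of Serre's mass formula \cite{Se} and Deligne's close fields \cite{De}. The corresponding first order theory is that of Frobenius--Witt differentials \cite{Sa,Mao,Sh}. Over a field, the collision of arcs is the factorization structure of \cite{BD,KV}.
\end{remark}

\section{Log discrepancies}\label{s:disc}

In this section, we recall some standard notions. Throughout the paper, $(R,\fm,k)$ is a regular local ring of dimension $n\ge1$ with $k$ perfect.

\begin{construction}[Divisorial valuations]\label{div}
A \emph{quadratic transform} of a regular local ring $S$ is a local ring of the blowup of $\fm_S$ at a point, not necessarily closed, over $\fm_S$. A \emph{model} of $R$ is a ring obtained from $R$ by finitely many quadratic transforms. A model $S$ of dimension $r$ is regular, and its residue field $k_S$ is finitely generated of transcendence degree $n-r$ over $k$.

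A \emph{divisor} $E$ over $R$ is a discrete valuation ring of $\mathrm{Frac}(R)$ that dominates $R$ and whose residue field has transcendence degree $n-1$ over $k$. By \cite[Proposition 3]{Ab}, the sequence of quadratic transforms dominated by $E$ ends with $E$ itself:
\[ R=S_0\subset S_1\subset\dots\subset S_l=\cO_E. \]
The log discrepancy of $E$ is
\begin{equation}\label{Aformula}
A(E)=1+\sum_{i<l}(\dim S_i-1)\ord_E(\fm_{S_i}).
\end{equation}
A \emph{divisorial valuation} is one of the form $v=q\ord_E$ with $q$ a positive integer, and we set $A(v)=qA(E)$.
\end{construction}

\begin{definition}
Given nonzero ideals $\fa_1,\dots,\fa_r\subset\fm$ and $d\in\mathbf{R}^r_{\ge0}$, write $\fa^d=\prod\fa_j^{d_j}$. The pair $(R,\fa^d)$ is \emph{log canonical} (lc) if $A(v)\ge\sum d_jv(\fa_j)$ for all divisorial valuations $v$. For a single ideal, $\lct(\fa)=\inf_vA(v)/v(\fa)$. We abbreviate $\fa+\fm^N$ to $\fa(N)$.
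\end{definition}

\begin{remark}[Comparison with the usual definition]\label{snc}
For excellent $R$, allowing divisors $E$ with other centers does not change this notion. Indeed, realize $E$ on a normal proper birational model on which $\fm$ is invertible, and localize at a generic point of the intersection of $E$ with the closed fibre. After resolving this surface \cite{Li}, the divisor $E$ meets a divisor $F$ over $\fm$ transversally. The monomial valuation with weights $(q,1)$ is centered at $\fm$, has log discrepancy $qA(E)+A(F)$, and is at least $q\ord_E$. Now let $q\to\infty$. In particular, if $(R,\fa^d)$ has a log resolution, then log canonicity can be tested on the finitely many components appearing there \cite[Corollary 2.11]{Ko2}.
\end{remark}

\begin{remark}[Enlarging $R$]\label{enlarge}
Let $R'$ be the completed strict henselization of $R$. The models of $R'$ are the localizations of the rings $S\otimes_RR'$ at primes over $\fm_S$, where $S$ is a model of $R$. Each has the same dimension as $S$, and its maximal ideal is generated by $\fm_S$. Thus restriction is a surjection from divisorial valuations of $R'$ to those of $R$, and it preserves $A$. We shall therefore assume from now on that $R$ is complete and $k$ is algebraically closed.
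\end{remark}

\section{Discs}\label{s:discs}

In this section, we describe the rings that replace $k[[t]]$. In \S\S\ref{s:discs}--\ref{s:fusion}, we assume that $k$ has characteristic $p>0$; we allow $p=0$ in $R$. In residue characteristic $0$, the same arguments apply to ordinary arcs: one replaces $W(B)$ by $B$, and omits perfections and the relations $p=u$ and $p=g$ below.

\begin{lemma}[Expansions]\label{expand}
Let $B$ be a perfect $k$-algebra, and let $Q\in W(B)[t]$ be a nonempty product of factors $t-[\varepsilon]$ with $\varepsilon\in B$. Let $P$ be the $Q$-adic completion of $W(B)[t]$. Fix $u\in QP$, and set $\cO=P/(p-u)$. Let $1=\pi_0,\pi_1,\dots$ be a sequence tending $Q$-adically to $0$ such that each $\pi_{j+1}/\pi_j$ is one of the factors of $Q$. Then every element of $\cO$ is uniquely of the form $\sum_{j\ge0}[b_j]\pi_j$ with $b_j\in B$. This expansion is compatible with base change in $B$.
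\end{lemma}
\begin{proof}
The element $p-u$ acts as $p$, hence injectively, on each $Q^mP/Q^{m+1}P$. So $\cO$ is $Q$-adically complete, and $Q$ is a nonzerodivisor in $\cO$. Each factor $\ell$ of $Q$ is then a nonzerodivisor, and $\cO/\ell=W(B)/p=B$. The claim follows.
\end{proof}

\begin{definition}[Discs and digits]
Let $\kappa/k$ be a perfect field. A \emph{disc} over $\kappa$ is a complete discrete valuation ring $\cO$, of either characteristic, with residue field $\kappa$ and a chosen uniformizer $t$. If $f=\sum[b_j]t^j\in\cO$, we call $b_j$ the \emph{digit of order $j$} of $f$.
\end{definition}

For any $u\in tW(\kappa)[[t]]$ mapping to $p\in\cO$, we have $\cO=W(\kappa)[[t]]/(p-u)$, since a surjection of discrete valuation rings is bijective. Thus the digits of $p$ govern the arithmetic of $\cO$. We need the following precise form of this observation.

\begin{lemma}[Fields of definition]\label{ring}
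Let $\cO$ be a disc over $\kappa$, and let $\kappa'\subset\kappa$ be a perfect subfield. Write $D_m(\kappa')\subset\cO/t^{m+1}$ for the set of elements whose digits lie in $\kappa'$. If $p\in D_m(\kappa')$, then $D_m(\kappa')$ is an artinian local subring with residue field $\kappa'$.
\end{lemma}
\begin{proof}
It suffices to identify $D_m(\kappa')$ with the image $D$ of $W(\kappa')[t]$. By hypothesis $p\in tD$, so each element of $D$ has the form $[b]+tf$ with $b\in\kappa'$ and $f\in D$. Now iterate.
\end{proof}

\begin{remark}[Discs and prisms]
With $\delta(t)=0$, the pair $(P,(p-u))$ of Lemma~\ref{expand} is a prism in the sense of \cite{BS}. A map $R\to\cO$ therefore gives a point $\Spf(P)\to\WCart_{\Spf(R)}$, as in \cite[\S3]{BL}. This is the source of the constructions below, but we shall not use it.
\end{remark}

\section{The arc space}\label{s:arcs}

In this section, we show that arcs on a regular ring are freely parametrized by digits. We then compute how their codimension changes under blowing up.

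\begin{definition}[Arcs]
An \emph{arc} on a model $S$ is a local $W(k)$-algebra map $\gamma:S\to\cO$ to a disc over some $\kappa$. Write $\ord_\gamma(s)$ for the $t$-adic order of $\gamma(s)$. Let $\kappa_m(S,\gamma)\subset\kappa$ be the perfect subfield generated by the digits of order $\le m$ of all elements of $\gamma(S)$.

\emph{Coordinates} on a model $S$ of dimension $r$ are elements $y_1,\dots,y_n$ such that $y_1,\dots,y_r$ generate $\fm_S$ and $y_{r+1},\dots,y_n$ lift a separating transcendence basis of $k_S/k$.
\end{definition}

\begin{proposition}[Smoothness over $\mathbf{F}_1$]\label{smooth}
Let $y_1,\dots,y_n$ be coordinates on a model $S$.
\begin{enumerate}
\item For any perfect field $\kappa\supset k_S$ and any $a_{ij}\in\kappa$, there is an arc $\gamma$ over $\kappa$, inducing the given map on residue fields, with $\gamma(y_i)=[\bar y_i]+\sum_{j\ge1}[a_{ij}]t^j$.
\item For any arc $\gamma$, the perfect field $\kappa_m(S,\gamma)$ is generated by $k_S$ and the digits of order $\le m$ of the elements $\gamma(y_i)$.
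\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $C$ be the completion of the local \'etale $W(k)[Y_{r+1},\dots,Y_n]_{(p)}$-algebra with residue field $k_S$. By Hensel's lemma, $Y_i\mapsto y_i$ defines a surjection $C[[Y_1,\dots,Y_r]]\to\widehat S$. Choose $g\in(Y_1,\dots,Y_r)$ mapping to $p$. The quotient by $p-g$ is regular of dimension $r$, so it equals $\widehat S$. Again by Hensel's lemma, the given series define a map $\psi:C[[Y_1,\dots,Y_r]]\to W(\kappa)[[t]]$, and $\psi(g)\in(t)$. Take $\cO=W(\kappa)[[t]]/(p-\psi(g))$.

(2) Let $\kappa'$ be the perfect field generated by the indicated elements, and set $D_j=D_j(\kappa')$. We prove by induction on $j\le m$ that $D_j$ is a ring containing the image of $S$. This is clear for $j=0$. For $j>0$ and $i\le r$, we have $\gamma(y_i)\in tD_{j-1}$ modulo $t^{j+1}$. By induction, it follows that $\gamma(\fm_S)\subset tD_{j-1}\subset D_j$. As $p\in\fm_S$, Lemma~\ref{ring} shows that $D_j$ is an artinian local ring.

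Its preimage $S'\subset S$ contains $\fm_S$, and $S'/\fm_S$ is a subfield of $k_S$ containing $k(\bar y_{r+1},\dots,\bar y_n)$. So for any $s\in S$, there is a monic $F\in S'[T]$ with $F(s)\in\fm_S$ and $F'(s)$ a unit. Then $F-F(s)$ lies in $S'[T]$. By Hensel's lemma in $D_j$ and in $\cO/t^{j+1}$, its simple root $s$ lies in $S'$.
\end{proof}

\begin{construction}[The arc space]\label{arcspace}
Fix a presentation $R=W(k)[[x_1,\dots,x_n]]/(p-g)$ with $g\in(x_1,\dots,x_n)$. Set
\[ \Arc_R=\Spec k[a_{ij}:1\le i\le n,\ j\ge1]_{\perf}. \]
A point $a\in\Arc_R(\kappa)$ gives series $x_i(t)=\sum_j[a_{ij}]t^j$, and hence an arc with values in $W(\kappa)[[t]]/(p-g(x(t)))$. Every arc on $R$ is isomorphic to exactly one of these. The function $\ord_\gamma$ depends only on the underlying point of $\Arc_R$. We call $a=0$ the \emph{origin}.
\end{construction}

\begin{example}
For $R=W(k)$, we may take $n=1$ and $g=x$. The point $a$ then corresponds to the Eisenstein series $p-\sum[a_j]t^j$, and the origin corresponds to $\kappa[[t]]$.
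\end{example}

\begin{definition}[Codimension]
The \emph{codimension} of an arc $\gamma$ on a model $S$ is
\[ c_S(\gamma)=\lim_{m\to\infty}\big(n(m+1)-\trdeg_k\kappa_m(S,\gamma)\big)\in\mathbf{N}\cup\{\infty\}. \]
\end{definition}

By Proposition~\ref{smooth}~(2), this sequence is nondecreasing. Its limit is finite exactly when $\trdeg(\kappa_{m+1}/\kappa_m)=n$ for all $m\gg0$. In that case $\gamma(\fm_S)\ne0$.

\begin{lemma}[Change of variables]\label{blowup}
Let $\gamma$ be an arc on a model $S$ of dimension $r$, and assume $e=\ord_\gamma(\fm_S)$ is finite. Let $S_1$ be the quadratic transform of $S$ to which $\gamma$ extends as a local map. Then
\[ c_S(\gamma)=c_{S_1}(\gamma)+(r-1)e. \]
\end{lemma}
\begin{proof}
We omit $\gamma$ from the notation. Choose coordinates with $\ord(y_1)=e$. Then $S_1$ is a localization of $S[z_2,\dots,z_r]$, where $z_i=y_i/y_1$. Put $K_m=\kappa_m(S)$ and $L_m=\kappa_m(S_1)$. Let $\Sigma_m$ be the list of the $e(n-r+1)$ digits of orders $m+1,\dots,m+e$ of $y_1,y_{r+1},\dots,y_n$. We claim that
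\begin{equation}\label{fields}
K_{m+e}=L_m(\Sigma_m)_{\perf}.
\end{equation}
The local ring $D_m(K_{m+e})$ contains the images of $S$ and of $y_i/t^e$ for $i\le r$. As $y_1/t^e$ is a unit, it also contains the image of $S_1$. This gives the inclusion $\supset$. Conversely, let $\kappa'$ be the right side of \eqref{fields}. The ring $D_m(\kappa')$ contains $z_i$ and $y_1/t^e$, and hence their product $y_i/t^e$. So $\kappa'$ contains the digits of order $\le m+e$ of all the coordinates, and Proposition~\ref{smooth}~(2) gives the inclusion $\subset$.

By \eqref{fields}, we have $\trdeg(K_{m+e}/L_m)\le e(n-r+1)$, whence $c_S\ge c_{S_1}+(r-1)e$. For the reverse inequality, we may assume $c_{S_1}<\infty$. Then $\trdeg(L_{m+e}/L_m)=ne$ for $m\gg0$. By Lemma~\ref{ring}, the perfect field $L_{m+e}$ is generated over $K_{m+e}$ by the $e(r-1)$ digits of orders $m+1,\dots,m+e$ of $z_2,\dots,z_r$. Hence $\trdeg(K_{m+e}/L_m)\ge e(n-r+1)$, as required.
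\end{proof}

\begin{proposition}[Log discrepancy as codimension]\label{contact}\leavevmode
\begin{enumerate}
\item If $\gamma$ is an arc on $R$ with $c_R(\gamma)<\infty$, then $\ord_\gamma$ is a divisorial valuation and $A(\ord_\gamma)\le c_R(\gamma)$.
\item Every divisorial valuation $v$ has the form $\ord_\gamma$ with $c_R(\gamma)=A(v)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Follow the quadratic transforms along $\gamma$. By Lemma~\ref{blowup}, the codimension drops whenever we blow up a model of dimension $\ge2$. So we reach a model of dimension one, which is $\cO_E$ for a divisor $E$. Let $q<\infty$ be the order along $\gamma$ of a uniformizer $y_1$ of $\cO_E$. Then $\ord_\gamma=q\ord_E$. Lemma~\ref{blowup} and \eqref{Aformula} give
\[ c_R(\gamma)=c_{\cO_E}(\gamma)+q(A(E)-1). \]
The digits of $y_1$ of order $<q$ vanish, so $c_{\cO_E}(\gamma)\ge q$ by Proposition~\ref{smooth}~(2).

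(2) Write $v=q\ord_E$. Apply Proposition~\ref{smooth}~(1) to $\cO_E$, taking $a_{1j}=0$ for $j<q$ and all other $a_{ij}$ algebraically independent over the residue field of $\cO_E$. The resulting arc has $c_{\cO_E}(\gamma)=q$, and we conclude by the same formula.
\end{proof}

\section{Collisions}\label{s:fusion}

In this section, we degenerate $\Arc_R\times\Arc_R$ to a subspace of $\Arc_R$, and deduce Theorem~\ref{main}. We keep the presentation of Construction~\ref{arcspace}, and work with perfect schemes over $k$.

\begin{construction}[Two discs coming together]\label{family}
Let $B=k[\varepsilon,b_{ij}:1\le i\le n,\ j\ge2]_{\perf}$. Set
\[ t_1=t,\qquad t_2=t-[\varepsilon],\qquad Q=t_1t_2. \]
In the $Q$-adic completion $P$ of $W(B)[t]$, define
\[ x_i(t)=\sum_{j\ge1}\big([b_{i,2j}]+[b_{i,2j+1}]t\big)Q^j. \]
Then $g(x(t))\in QP$. So Lemma~\ref{expand} applies to the $R$-algebra $\cO=P/(p-g(x(t)))$.

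Over $\varepsilon=0$, we have $Q=t^2$. This fibre is thus the family of arcs with digits $a_{i1}=0$ and $a_{ij}=b_{ij}$ for $j\ge2$. Over $B[1/\varepsilon]$, the elements $t_1$ and $t_2$ are comaximal. So the corresponding ring splits as $\cO_1\times\cO_2$, where $\cO_\nu$ is a family of discs with uniformizer $t_\nu$. Taking the digits $a^{(\nu)}_{ij}$ of $x_i$ in $\cO_\nu$ defines a map over $\mathbf{G}_m$:
\[ \theta:\Spec B[1/\varepsilon]\to\mathbf{G}_m\times\Arc_R\times\Arc_R. \]
\end{construction}

\begin{lemma}\label{triangular}
The map $\theta$ is an isomorphism. For every $M$, it identifies the perfect subring generated by $\varepsilon^{\pm1}$ and the $b_{ij}$ with $j\le2M+1$ with the one generated by $\varepsilon^{\pm1}$ and the $a^{(\nu)}_{ij}$ with $j\le M$. It carries the locus $b=0$ to the product of $\mathbf{G}_m$ with the two origins.
\end{lemma}
\begin{proof}
Fix $j$, and let $x_i^{<}$ be the sum of the terms of $x_i(t)$ involving $Q,\dots,Q^{j-1}$. The digit of order $j$ of $x_i^{<}$ in $\cO_\nu$ is determined by the image of $x_i^{<}/t_\nu$ in
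\[ \cO_\nu/t_\nu^j=W(B[1/\varepsilon])[[t_\nu]]/\big(t_\nu^j,\ p-g(x^{<})\big). \]
So it is a function of $\varepsilon^{\pm1}$ and the $b_{i'j'}$ with $j'<2j$. Up to adding such functions, we therefore have
\[ a^{(1)}_{ij}=(-\varepsilon)^jb_{i,2j}\qquad\text{and}\qquad a^{(2)}_{ij}=\varepsilon^j(b_{i,2j}+\varepsilon b_{i,2j+1}). \]
This is a block triangular change of variables with invertible diagonal blocks, which proves the first two assertions. The last is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{contact}~(2), there are arcs $\gamma_\nu$ with $\ord_{\gamma_\nu}=v_\nu$ and codimension $c_\nu\le A(v_\nu)$. Let $Z_\nu\subset\Arc_R$ be the closure of the corresponding point.

We may assume that $Z_\nu$ contains the origin. Indeed, adjoin a transcendental element $\lambda$ to the residue field, and replace the uniformizer $t$ by $[\lambda]^{-1}t$. This leaves $\ord_{\gamma_\nu}$ unchanged and replaces $a_{ij}$ by $\lambda^ja_{ij}$. The new closure contains both the old one (at $\lambda=1$) and the origin (at $\lambda=0$).

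As $c_\nu$ is finite, for $M\gg0$ the set $Z_\nu$ is pulled back from an irreducible closed subset of dimension $d_\nu=n(M+1)-c_\nu$ in the space of digits of order $\le M$. Let $\mathcal{Z}\subset\Spec B$ be the closure of $\theta^{-1}(\mathbf{G}_m\times Z_1\times Z_2)$. By Lemma~\ref{triangular}, it is pulled back from an irreducible closed subset $\mathcal{Z}^M$ of dimension $1+d_1+d_2$ in the affine space with coordinates $\varepsilon$ and $b_{ij}$ for $j\le2M+1$.

Since both $Z_\nu$ contain the origin, $\mathcal{Z}^M$ contains the line $b=0$. So it meets the hyperplane $\varepsilon=0$, and every component of the intersection has dimension $d_1+d_2$. Choose one, and let $\gamma$ be the arc given by the generic point of its preimage in $\mathcal{Z}$. Then
\[ c_R(\gamma)=n(2M+2)-d_1-d_2=c_1+c_2. \]
By Proposition~\ref{contact}~(1), $v=\ord_\gamma$ is a divisorial valuation with $A(v)\le A(v_1)+A(v_2)$.

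Now let $h\in R$ be nonzero, and put $m_\nu=v_\nu(h)$. Expand the image of $h$ in $\cO$ as $\sum[h_j]\pi_j$, using a sequence as in Lemma~\ref{expand} with $\pi_{m_1+m_2}=t_1^{m_1}t_2^{m_2}$. The generic point of $\mathcal{Z}$ lies over the generic points of $Z_1$ and $Z_2$, so there $h$ is divisible by $t_1^{m_1}t_2^{m_2}$. Hence the functions $h_j\in B$ with $j<m_1+m_2$ vanish on all of $\mathcal{Z}$. Over $\varepsilon=0$ we have $\pi_j=t^j$, and therefore $v(h)\ge m_1+m_2$.
\end{proof}

\begin{remark}\label{rational}
Clearing denominators, we see that Theorem~\ref{main} also holds for positive rational multiples of divisorial valuations. We allow such multiples from now on.
\end{remark}

\section{Log canonical thresholds}\label{s:lct}

In this section, we deduce Theorem~\ref{madic}. The first two propositions express convexity. The third reflects the fact that arcs do not refer to a base ring.

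\begin{proposition}[The summation formula]\label{sum}
For nonzero ideals $\fa_1,\dots,\fa_r\subset\fm$, we have
\[ \lct(\fa_1+\dots+\fa_r)=\max\{d_1+\dots+d_r:(R,\fa^d)\text{ is lc}\}. \]
\end{proposition}
\begin{proof}
For $m\in\mathbf{R}^r_{\ge0}$, let $\Phi(m)=\inf\{A(v):v(\fa_j)\ge m_j\text{ for all }j\}$. This function is finite, monotone and homogeneous. It is subadditive by Theorem~\ref{main}, and hence convex. A pair $(R,\fa^d)$ is lc exactly when $\Phi(m)\ge\langle d,m\rangle$ for all $m$. Moreover, $\lct(\sum\fa_j)=\Phi(1,\dots,1)$. This gives the inequality $\ge$. For equality, let $d$ be a subgradient of $\Phi$ at $(1,\dots,1)$. Monotonicity gives $d\ge0$, while homogeneity gives $\sum d_j=\Phi(1,\dots,1)$ and $\Phi\ge\langle d,-\rangle$.
\end{proof}

\begin{proposition}[Removing a truncation]\label{remove}
Fix $s\ge0$, $d\in\mathbf{R}^r_{\ge0}$ and $N\ge1$. Assume that $(R,\fm^s\prod\fa_j(N+1)^{d_j})$ is lc, and that
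\[ \inf_{v(\fm)=1}\Big(A(v)-s-\sum d_j\,v(\fa_j(N))\Big)=0. \]
Then $(R,\fm^s\fa^d)$ is lc.
\end{proposition}
\begin{proof}
Let $w$ be a divisorial valuation, scaled so that $w(\fa_j)\le1$ for all $j$. Given $v$ with $v(\fm)=1$, Theorem~\ref{main} provides $v'\ge v+w$ with $A(v')\le A(v)+A(w)$. We have $v'(\fm)\ge1+w(\fm)$. Since $v(\fa_j(N))+w(\fa_j)\le N+1\le v'(\fm^{N+1})$, we also have
\[ v'(\fa_j(N+1))\ge v(\fa_j(N))+w(\fa_j). \]
Applying the lc hypothesis to $v'$ now gives
\[ \Big(A(v)-s-\sum d_j\,v(\fa_j(N))\Big)+\Big(A(w)-s\,w(\fm)-\sum d_j\,w(\fa_j)\Big)\ge0. \]
The first term can be made arbitrarily small, so the second is nonnegative.
\end{proof}

\begin{proposition}[Changing the ring]\label{close}
Let $N\ge2$. Assume that an isomorphism $R/\fm^N\simeq R'/\fm'^N$ matches proper ideals $\fb\supset\fm^N$ and $\fb'\supset\fm'^N$. Then $\lct(\fb)=\lct(\fb')$.
\end{proposition}
\begin{proof}
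The isomorphism persists after the reduction in Remark~\ref{enlarge}. Choose corresponding generators $x_i$ of the maximal ideals. The two rings are then presented by series $g$ and $g'$ that we may take to agree modulo $(x)^N$.

Fix digits $a\ne0$, and let $\gamma$ and $\gamma'$ be the corresponding arcs on $R$ and $R'$. They have the same codimension, and the same order $e$ on the maximal ideals. The two discs agree modulo $t^{Ne}$, compatibly with the maps from $R/\fm^N\simeq R'/\fm'^N$. As $\fb$ and $\fb'$ have order $\le Ne$, we get $\ord_\gamma(\fb)=\ord_{\gamma'}(\fb')$. By Proposition~\ref{contact}, we have $\lct(\fb)=\inf_\gamma c_R(\gamma)/\ord_\gamma(\fb)$, and likewise for $\fb'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{madic}]
Part (1) is Proposition~\ref{sum}. For (2), Proposition~\ref{close} shows that $\fa(N+1)$ and $\fa'(N+1)$ have the same threshold $c$. Blowing up the closed point shows that $\lct(\fm^{N+1})\le n/(N+1)$. So by (1), both $\lct(\fa)$ and $\lct(\fa')$ lie in $[c-\frac{n}{N+1},c]$.

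Assume now that $\lct(\fa(N))=c$. Then $\lct(\fa'(N))=c$ as well, again by Proposition~\ref{close}. Since $v(\fa(N))\le Nv(\fm)$ for all $v$, Proposition~\ref{remove} applies to both rings with $s=0$ and $d=c$. It gives $\lct(\fa)=c=\lct(\fa')$.
\end{proof}

\section{The ascending chain condition}\label{s:acc}

In this section, we prove Theorem~\ref{acc} by passing to a limit of rings. Resolution is needed only for the limit, which has equal characteristic $0$ if the residue characteristics tend to infinity. A resolution of the limit directly controls only $\fm$-primary ideals in the approximating rings. Proposition~\ref{remove} bridges the gap.

\begin{definition}[Principalization]\label{princ}
We say that $R$ \emph{admits principalization} if the following holds for every nonzero ideal $\fb$. There is a finite sequence of blowups $Y\to\Spec R$, with regular centers lying over $V(\fb)$, such that $\fb\cO_Y$ is the ideal of a divisor with simple normal crossings support.
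\end{definition}

For complete $R$, this is known in residue characteristic $0$ \cite{Hi,Te}, and in dimension $\le3$ by \cite[Proposition 4.4]{CP} and \cite{CJS}.

\begin{construction}[Limits of regular local rings]\label{limit}
Let $(R_i,\fm_i,k_i)_{i\in\mathbf{N}}$ be complete regular local rings of dimension $n$ with algebraically closed residue fields. Fix a nonprincipal ultrafilter $\mathcal{U}$ on $\mathbf{N}$; the phrase ``almost all $i$'' refers to $\mathcal{U}$. Following \cite{Sch}, set
\[ R=\varprojlim_M\ \prod\nolimits_{\mathcal{U}}R_i/\fm_i^M. \]
This is a complete local ring whose associated graded ring is a polynomial ring in $n$ variables over the algebraically closed field $k=\prod_{\mathcal{U}}k_i$. So $R$ is regular of dimension $n$, and $R/\fm^M=\prod_{\mathcal{U}}R_i/\fm_i^M$. A sequence of ideals $\fa_i\subset\fm_i$ has a \emph{limit} $\fa\subset\fm$, whose image in each $R/\fm^M$ is the ultraproduct of the images of the $\fa_i$.
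\end{construction}

\begin{lemma}[Spreading out a resolution]\label{spread}
Assume that $R$ admits principalization. Let $\fb_{i1},\dots,\fb_{ir}\subset\fm_i$ be ideals containing $\fm_i^N$, with limits $\fb_1,\dots,\fb_r$. Then there is a log resolution of $\prod_j\fb_j$, with components $D_\alpha$, having the following property. For almost all $i$, there is a log resolution of $\prod_j\fb_{ij}$ with components $D_{i\alpha}$ such that
\[ A(D_{i\alpha})=A(D_\alpha)\qquad\text{and}\qquad\ord_{D_{i\alpha}}(\fb_{ij})=\ord_{D_\alpha}(\fb_j). \]
\end{lemma}
\begin{proof}
Let $Y=Y_l\to\dots\to Y_0=\Spec R$ principalize $\prod\fb_j$. We may assume that each center $Z_h\subset Y_h$ is connected, so it is a smooth projective $k$-variety. Write $I_h\supset\fm\cO_{Y_h}$ for its ideal. Fix $M>N+l$.

A finite diagram of finite type schemes and coherent sheaves over $R/\fm^M$ involves finitely many elements of this ring. So it spreads out to a diagram over $R_i/\fm_i^M$ for almost all $i$. For a finite set $z$ of variables, the map $(R/\fm^M)[z]\to\prod_{\mathcal{U}}(R_i/\fm_i^M)[z]$ is faithfully flat. Indeed, this is \cite[Theorem 1.8]{vdDS} for $M=1$, and follows in general from the local criterion of flatness. Thus spreading out preserves exact sequences and equalities of ideals. It also preserves smoothness, irreducibility and dimension of varieties over the residue field.

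We inductively construct regular schemes $Y_{ih}$ over $R_i$ whose reductions modulo $\fm_i^{M-h}$ spread out the reduction of $Y_h$ modulo $\fm^{M-h}$. Given $Y_{ih}$, the center $Z_h$ spreads out to a smooth $k_i$-variety $Z_{ih}\subset Y_{ih}$, and we let $Y_{i,h+1}$ be its blowup. As the centers are regularly embedded, the reduction of $Y_{h+1}$ modulo $\fm^{M-h-1}$ is $\operatorname{Proj}\operatorname{Sym}(I_h/\fm^{M-h-1}I_h)$, and similarly for $Y_{i,h+1}$. Since $\fm^{M-h}\cO_{Y_h}\subset\fm^{M-h-1}I_h$, the sheaf in question is computed on the reduction of $Y_h$ modulo $\fm^{M-h}$. This completes the induction.

The $D_\alpha$ and their intersections spread out to smooth varieties of the same dimensions. So the $D_{i\alpha}$ form a simple normal crossings divisor on $Y_{il}$. Let $\fq$ be one of the ideals $\fb_j\cO_Y$ or $I_h\cO_Y$, and write $\fq=\cO_Y(-\sum q_\alpha D_\alpha)$. Let $\fq_i$ be the corresponding ideal on $Y_{il}$, and put $\fq_i'=\cO(-\sum q_\alpha D_{i\alpha})$. These two ideals agree modulo $\fm_i^{N+1}$, and $\fq_i\supset\fm_i^N\cO$. Hence $\fq_i=\fq_i'+\fm_i\fq_i$, and Nakayama's lemma gives $\fq_i=\fq_i'$.

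For $\fq=\fb_j\cO_Y$, this proves the assertion about orders. For $\fq=I_h\cO_Y$, it proves the one about log discrepancies: the relative canonical divisor is the sum over $h$ of $\operatorname{codim}(Z_h)-1$ times the divisor of $I_h\cO_Y$.
\end{proof}

\begin{proposition}[Log canonicity in the limit]\label{semicont}
Assume that $R$ admits principalization. Let $\fa_{i1},\dots,\fa_{ir}\subset\fm_i$ be nonzero ideals with limits $\fa_1,\dots,\fa_r$, and let $d\in\mathbf{R}^r_{>0}$.
\begin{enumerate}
\item If $d_i\to d$ and all the pairs $(R_i,\fa_i^{d_i})$ are lc, then the $\fa_j$ are nonzero and $(R,\fa^d)$ is lc.
\item If the $\fa_j$ are nonzero and $(R,\fa^d)$ is lc, then $(R_i,\fa_i^d)$ is lc for almost all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Blowing up the closed point gives $\sum_jd_{ij}\ord_{\fm_i}(\fa_{ij})\le n$. So the orders of the $\fa_{ij}$ are bounded, and $\fa_j\ne0$. For each $N$, the pairs $(R_i,\prod\fa_{ij}(N)^{d_{ij}})$ are lc. By Lemma~\ref{spread}, so is $(R,\prod\fa_j(N)^{d_{ij}})$ for almost all $i$, and hence so is $(R,\prod\fa_j(N)^{d_j})$. Any given $v$ satisfies $v(\fa_j)=v(\fa_j(N))$ for $N\gg0$, so $(R,\fa^d)$ is lc.

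(2) Let $s\ge0$ be maximal such that $(R,\fm^s\fa^d)$ is lc. On a log resolution of $\fm\prod\fa_j$, there is a divisor $E$ over $\fm$ at which this pair has log discrepancy $0$. Choose $N$ with $\ord_E(\fa_j)\le N\ord_E(\fm)$ for all $j$. The pairs
\[ \Big(R,\ \fm^s\prod\fa_j(N+1)^{d_j}\Big)\qquad\text{and}\qquad\Big(R,\ \fm^s\prod\fa_j(N)^{d_j}\Big) \]
are lc. The second has log discrepancy $0$ at $E$, and therefore at some component of any log resolution.

Apply Lemma~\ref{spread} to the ideals $\fm_i$, $\fa_{ij}(N)$ and $\fa_{ij}(N+1)$ simultaneously. For almost all $i$, we find that $(R_i,\fm_i^s\prod\fa_{ij}(N+1)^{d_j})$ is lc, and that $(R_i,\fm_i^s\prod\fa_{ij}(N)^{d_j})$ has log discrepancy $0$ at some divisor over $\fm_i$. By Proposition~\ref{remove}, the pair $(R_i,\fm_i^s\fa_i^d)$ is lc, and hence so is $(R_i,\fa_i^d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{acc}]
If either assertion fails, there is a strictly increasing sequence of positive thresholds $c_i$, coming from rings $R_i$ that we may take to be as in Construction~\ref{limit}. In case (1), we can arrange that the residue characteristics tend to infinity, so $R$ has residue characteristic $0$. In both cases, $R$ admits principalization.

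Write $(R_i,\fa_i^{d_i})$ for the lc pair at the threshold $c_i$, grouping both kinds of ideals together. Each exponent lies in $I$ or in $c_iI$, so the exponents are bounded below by a positive constant. Their sum is at most $n$. Thus the number of ideals, the numbers $c_i$ and the elements of $I$ that occur are all bounded. After passing to a subsequence, the number of ideals of each kind is constant, and the element of $I$ attached to each ideal is nondecreasing in $i$.

Let $c=\lim c_i$ and $d=\lim d_i$. By Proposition~\ref{semicont}~(1), the pair $(R,\fa^d)$ is lc. By Proposition~\ref{semicont}~(2), so is $(R_i,\fa_i^d)$ for almost all $i$. But $d$ dominates the vector obtained from $d_i$ by replacing $c_i$ with $c$. So $c_i\ge c$, which is a contradiction.
\end{proof}

\begin{corollary}[Uniform finite determinacy]\label{determinacy}
For all $n$ and $c>0$, there are $N$ and $p_0$ with the following property. Let $R$ be a regular local ring of dimension $n$ with perfect residue field of characteristic $p>p_0$, and let $\fa\subset\fm$ be a nonzero ideal. Then $(R,\fa^c)$ is lc if and only if $(R,\fa(N)^c)$ is lc. Under the hypothesis of Theorem~\ref{acc}~(2), no restriction on $p$ is needed.
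\end{corollary}
\begin{proof}
Otherwise there are pairs $(R_i,\fa_i^c)$ that are not lc although $(R_i,\fa_i(i)^c)$ is lc, and whose limit ring admits principalization. The sequences $\fa_i$ and $\fa_i(i)$ have the same limit. This contradicts Proposition~\ref{semicont}.
\end{proof}

\begin{example}[Tilting log canonical pairs]
Take $N\ge2$ and $p>p_0$ as in Corollary~\ref{determinacy}, and assume $p\in\fm^N$. Then $R/\fm^N\simeq k[[x_1,\dots,x_n]]/(x)^N$. Let $\fa^\flat\subset k[[x]]$ be any nonzero ideal with the same image as $\fa$. By Corollary~\ref{determinacy} and Proposition~\ref{close}, the pair $(R,\fa^c)$ is lc if and only if $(k[[x]],(\fa^\flat)^c)$ is lc.
\end{example}

\section{Some questions}

In this section, we record two problems that the arguments above leave open.

\begin{question}
Can principalization be removed from Theorem~\ref{acc}~(2)? We used it twice: in Lemma~\ref{spread}, and to find the divisor $E$ in the proof of Proposition~\ref{semicont}~(2).
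\end{question}

\begin{question}
Does Theorem~\ref{main} hold when $R$ is only assumed to be klt? Our proof uses regularity to parametrize arcs freely, and to ensure that the family $\mathcal{Z}$ has a limit at $\varepsilon=0$.
\end{question}

\begin{thebibliography}{dFEM}

\bibitem[Ab]{Ab} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956).
\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Chiral algebras}, AMS Colloq. Publ. 51 (2004).
\bibitem[BL]{BL} B. Bhatt and J. Lurie, \emph{The prismatization of $p$-adic formal schemes}, arXiv:2201.06124.
\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).
\bibitem[CJS]{CJS} V. Cossart, U. Jannsen and S. Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270 (2020).
\bibitem[CP]{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I}, J. Algebra 320 (2008).
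\bibitem[dFEM]{dFEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, \emph{Shokurov's ACC conjecture for log canonical thresholds on smooth varieties}, Duke Math. J. 152 (2010).
\bibitem[dFM]{dFM} T. de Fernex and M. Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'ENS 42 (2009).
\bibitem[De]{De} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann (1984).
\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'ENS 34 (2001).
\bibitem[vdDS]{vdDS} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984).
\bibitem[ELM]{ELM} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004).
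\bibitem[Gr]{Gr} M. Greenberg, \emph{Schemata over local rings}, Ann. of Math. 73 (1961).
\bibitem[HMX]{HMX} C. Hacon, J. McKernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).
\bibitem[Hi]{Hi} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. 79 (1964).
\bibitem[IR]{IR} S. Ishii and A. Reguera, \emph{Singularities in arbitrary characteristic via jet schemes}, in Hodge theory and $L^2$-analysis, Adv. Lect. Math. 39 (2017).
\bibitem[KV]{KV} M. Kapranov and E. Vasserot, \emph{Vertex algebras and the formal loop space}, Publ. Math. IH\'ES 100 (2004).
\bibitem[Ko1]{Ko1} J. Koll\'ar, \emph{Which powers of holomorphic functions are integrable?}, arXiv:0805.0756.
\bibitem[Ko2]{Ko2} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200 (2013).
\bibitem[Li]{Li} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).
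\bibitem[MS]{MS} L. Ma and K. Schwede, \emph{Perfectoid multiplier/test ideals in regular rings and bounds on symbolic powers}, Invent. Math. 214 (2018).
\bibitem[Mao]{Mao} Z. Mao, \emph{Frobenius--Witt cotangent complex for derived rings}, arXiv:2608.04487.
\bibitem[Mu1]{Mu1} M. Musta\c{t}\u{a}, \emph{Singularities of pairs via jet schemes}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Mu2]{Mu2} M. Musta\c{t}\u{a}, \emph{The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem[Sa]{Sa} T. Saito, \emph{Frobenius--Witt differentials and regularity}, Algebra Number Theory 16 (2022).
\bibitem[Sch]{Sch} H. Schoutens, \emph{The use of ultraproducts in commutative algebra}, Lecture Notes in Math. 1999 (2010).
\bibitem[Se]{Se} J.-P. Serre, \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris 286 (1978).
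\bibitem[Sh]{Sh} K. Shimada, \emph{Frobenius--Witt cotangent complexes}, arXiv:2605.14803.
\bibitem[Te]{Te} M. Temkin, \emph{Functorial desingularization over $\mathbf{Q}$: boundaries and the embedded case}, Israel J. Math. 224 (2018).
\bibitem[Zh]{Zh} Z. Zhu, \emph{Log canonical thresholds in positive characteristic}, Math. Z. 287 (2017).

\end{thebibliography}

\end{document}
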